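\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\up}{\mathsf{u}}
\newcommand{\fl}{\mathsf{x}}
\newcommand{\sg}{\mathsf{z}}
\newcommand{\val}{\mathsf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Subset Convolution over Every Ring]
{Subset Convolution over Every Ring in\\
$2^n n(\log\log n)^{O(1)}$ Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ map the subsets of an $n$-element set to a ring.
Bj\"orklund, Husfeldt, Kaski, and Koivisto showed how to obtain all values of
\[
  (f*g)(S)=\sum_{T\subseteq S}f(T)g(S\setminus T)
\]
with $O(n^22^n)$ ring operations. We reduce this number to
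$2^n n(\log\log n)^{O(1)}$, over every ring and without division.
The main idea is an interpolation scheme in which each input set
withdraws from the evaluation points where it would make the M\"obius
transform expensive. The tools developed along the way also give the
M\"obius transform and the covering product over every ring in
$O(n^{1/2+\epsilon}2^n)$ operations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and Main Result}

Let $N=\{1,\ldots,n\}$ and let $R$ be a ring, not necessarily
commutative. The \emph{subset convolution} of $f,g\colon 2^N\to R$ and
the \emph{M\"obius transform} of $f$ are
\[
  (f*g)(S)=\sum_{T\subseteq S}f(T)g(S\setminus T)\,,\qquad
  \hat f(X)=\sum_{A\subseteq X}f(A)\,.
\]
Bj\"orklund, Husfeldt, Kaski, and Koivisto \cite{BHKK07} reduced the
former to the latter. They sort the sets by size, or \emph{rank},
transform each rank separately, and multiply polynomials in the rank
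at every $X$. Each of the $O(n)$ transforms takes $O(n2^n)$
operations by Yates's algorithm \cite{Yates}, so the total is
$O(n^22^n)$. The ranked transform has only $(n+1)2^n$ entries,
however, and one may hope to get by with about as many operations.
We come within a power of $\log\log n$ of this.

\begin{Thm}
\label{thm:main}
Over every ring, $2^n n(\log\log n)^{O(1)}$ operations suffice to
compute the subset convolution.
\end{Thm}

An operation is an addition, a subtraction, or a multiplication,
possibly by a fixed integer. For each $n$, one circuit serves all
rings.

Our starting point is a case in which Yates's algorithm is cheap.
Order $N$, and suppose that every input set contains clearly less
than half of every long prefix. Process the elements from last to
first. The supports of the intermediate arrays are then bounded by a
geometric sequence, and only the final steps matter. No single order
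suits all small sets. But the rank can be handled by evaluation and
interpolation, and each evaluation point may have an order of its
own. We represent a set by a polynomial that vanishes at the few
points whose orders do not suit it.

This leaves the sets of size close to $n/2$. They occupy few ranks,
and we show that many of these ranks can be recovered from a single
transform by applying sparse matrices. Both parts of the argument
need a faster M\"obius transform with integer coefficients, which we
construct first.

\subsection{Application to Related Problems}

The \emph{covering product} of \cite{BHKK07} sums $f(A)g(B)$ over all
pairs with $A\cup B=S$. It needs no ranks, and our transform gives a
smaller bound for it.

\begin{Thm}
\label{thm:moebius}
For every fixed $\epsilon>0$ and over every ring,
$O(n^{1/2+\epsilon}2^n)$ operations suffice to compute the M\"obius
transform, its inverse, and the covering product.
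\end{Thm}

Theorem~\ref{thm:main} carries over to the packing product, the
intersecting covering product, and the partitioning problems of
\cite{BHKK07}; see \S\ref{sect:variants}.

\subsection{Related Research and Discussion}

Recent work of OpenAI and of Alman has lowered the cost of the
Walsh--Hadamard transform over $\mathbb{Q}$ to $O(\sqrt n\,2^n)$; we
refer to the account by Ye \cite[\S14.3]{Ye}. Building on the former,
Tomar \cite[Theorems~E and~5.9]{Tomar} gives the bound
$O(n^{1/2+\epsilon}2^n)$ for the M\"obius transform over fields and
over commutative rings in which $30$ is a unit. Over the latter rings
he computes the subset convolution in $O(n^{3/2+\epsilon}2^n)$
operations \cite[Proposition~5.16]{Tomar}. This is the closest
published result that we know. We are not aware of a published
improvement on $O(n^22^n)$ for arbitrary rings.

Several ideas below are borrowed. Alman showed that a rational matrix
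with $t$ nonzero entries per row and column can be applied to
sufficiently many vectors with $\log^{O(1)}t$ operations per vector
entry; see \cite[Lemma~15.2]{Ye}. Our use of commutators and isolated
moves in \S\ref{sect:cube} is modeled on that construction. We give a
separate proof because we need integer coefficients and far fewer
vectors. The matrices of \S\ref{sect:seven} form a configuration of
the kind studied by Mermin \cite{Mermin}. Identity
(\ref{eq:clifford}) is classical in the theory of matrix
factorizations \cite{HUB}, and splitting polynomials by degree is
standard in depth reduction \cite{VSBR}. The separate treatment of
sets of unusual size follows Alman and Williams \cite{AW}. We remove
divisions by combining coprime multiples of the answer, as Cantor and
Kaltofen do \cite{CK}.

We do not reach $O(n2^n)$. The algorithm treats $\Theta(\log\log n)$
ranges of distances from the middle rank separately, and it spends
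$\Omega(n2^n)$ operations on each. Nor do we show that the factor $n$
is necessary. For comparison, the case $g=1$ needs
$\Omega(\sqrt n\,2^n)$ gates in linear circuits over a field, by
\cite[Theorem~E]{Tomar}, which relies on a theorem from an OpenAI
preprint. Our bounds count ring operations only, and the hidden
constants are far too large for practical use.

\subsection{Organization}

Section~\ref{sect:sums} develops circuits for large sums of commuting
matrices. Section~\ref{sect:moebius} applies them to the M\"obius
transform and proves Theorem~\ref{thm:moebius}.
Section~\ref{sect:conv} presents the interpolation scheme and proves
Theorem~\ref{thm:main}.

\section{Fast Sums of Commuting Matrices}
\label{sect:sums}

\subsection{Model of Computation}

Logarithms are binary, $[m]=\{1,\ldots,m\}$, and $[M,M']=MM'-M'M$.
A statement in brackets denotes its truth value, $0$ or $1$. We take
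$n$ to be sufficiently large. The proofs rely on three standard
facts.

\begin{itemize}
\item \emph{Transposition} \cite[Chapter~13]{BCS}. A linear circuit
of size $s$ for a matrix with at most $D$ rows and columns yields one
of size $O(s+D)$ for the transpose.
\item \emph{Polynomial arithmetic.} Over any ring, polynomials of
degree $d$ can be multiplied in $O(d\log d\log\log d)$ operations
\cite{CK}. Let $\mu_s$ be fixed monic integer polynomials whose
product $M$ has degree $d$. Reducing a polynomial of degree less than
$d$ modulo all $\mu_s$ takes $O(d\log^3d)$ operations. So does
forming $\sum_sv_sM/\mu_s$ when $\deg v_s<\deg\mu_s$
\cite[Chapter~10]{GG}.
\item \emph{Hoeffding's inequality} \cite{Hoeffding}. A sum of $k$
bits, drawn independently or without replacement from a fixed
population, exceeds its mean by at least $s$ with probability at most
$\exp(-2s^2/k)$. The same holds for the lower tail.
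\end{itemize}

All matrices have integer entries. They act on arrays indexed by the
joint states of finitely many \emph{registers}, and a matrix defined
on some registers acts as the identity on the others. On a single bit
we use
\[
 \up=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
 \fl=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
 \sg=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
 \val=\begin{pmatrix}0&0\\0&1\end{pmatrix},
\]
with a subscript naming the bit. Thus $[\val,\up]=\up$ and
$[\fl,\up]=\sg$, and the M\"obius transform is
$Z=\prod_{i\in N}(1+\up_i)$.

A matrix of order $D$ has \emph{cost $c\geq1$ with $\beta$ spare
bits} if, for some $W\leq2^\beta$, a linear circuit with integer
constants applies it to $W$ independent arrays in $cWD$ operations.
Any larger number of arrays can then be handled at cost $2c$.
Diagonal matrices and signed permutation matrices have cost $O(1)$.
Up to an absolute constant factor, costs add under sums and products,
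and a block diagonal matrix costs no more than its most expensive
block. Our reductions adjoin new registers and obtain the desired
matrix tensored with the identity. These registers count as spare
bits. Spare bits add up along a chain of reductions, but successive
calls can share them.

\subsection{Three Rules}

Given a family $\cP=(P_i)$ of matrices, take a new bit for each
index $i$, and let $c(\cP)$ be the cost of $\sum_i\up_iP_i$. The cost
of a union of families is at most a constant times the sum of their
costs. Let $h(t)$ be the cost of $\up_1+\cdots+\up_t$.

\emph{Filtering.} Suppose that every nonzero entry of $M$ changes an
integer function $\phi$ of the state by at most one. Let $\Pi_j$
project onto the states with $\phi\equiv j\pmod3$. The entries that
increase $\phi$ form the matrix $\sum_j\Pi_{j+1}M\Pi_j$, whose cost
is at most a constant times that of $M$. In particular, a subfamily
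of $\cP$ costs $O(c(\cP))$. Since $\fl=\up+\fl\up\fl$, we also see
that $\sum_i\fl_iP_i$ has cost $\Theta(c(\cP))$.

\emph{Twisting.} Let $T_i$ be signed permutation matrices that
commute with one another and with all $P_j$. Let $O$ apply
$\prod_iT_i^{b_i}$ when the new bits have the values $b_i$. Then
\[
  O\Bigl(\sum_i\up_iP_i\Bigr)O^{-1}=\sum_i\up_iT_iP_i\,.
\]
Hence the family $(T_iP_i)$ costs $O(c(\cP))$. In particular, a
family of $t$ commuting signed permutation matrices costs $O(h(t))$.

\emph{Fusing.} Suppose that every member of $\cP=(P_i)$ commutes
with every member of $\cQ=(Q_j)$, and let $i\mapsto j(i)$ be any map.
Using separate bits for the two index sets, we have
\[
 \Bigl[\sum_i\up_i\fl_{j(i)}P_i\,,\ \sum_j\up_jQ_j\Bigr]
 =\sum_i\up_i\sg_{j(i)}P_iQ_{j(i)}\,.
\]
Twisting inserts the factors $\fl_{j(i)}$ and removes the factors
$\sg_{j(i)}$. Hence the family $(P_iQ_{j(i)})$ costs
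$O(c(\cP)+c(\cQ))$.

\subsection{Seven Commuting Involutions}
\label{sect:seven}

Call commuting involutions \emph{independent} if no nonempty product
of distinct ones is the identity. We shall construct $m^3$
independent involutions, indexed by $y\in[m]^3$, from factors that
each depend on only two coordinates of $y$.

Throughout, the index $r\in\{1,2,3\}$ is read modulo $3$. Take six
bits named $(r,0)$ and $(r,1)$, and let $G$ be the finite group
generated by their matrices $\fl$ and $\sg$. For $a,b\in\{0,1\}$ and
$y\in\{0,1\}^3$, put
\[
 \tau_r(a,b)=\fl_{r,a}^{\,b}\,\sg_{r+1,1-b}^{\,a}\,,\qquad
 \gamma_y=\prod_r\tau_r(y_r,y_{r+1})\,.
\]
For fixed $r$, the elements $\tau_r(a,b)$ commute and square to $1$.
The three factors of $\gamma_y$ act on disjoint bits, so they commute
and $\gamma_y^2=1$. Moreover,
$\gamma_y\gamma_{y'}=(-1)^s\gamma_{y'}\gamma_y$, where, modulo $2$,
\[
 s=\sum_r(y_r+y'_r)(y_{r+1}y'_{r+2}+y'_{r+1}y_{r+2})
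  =\det(y+y',y,y')=0\,.
\]
Thus all $\gamma_y$ commute. We have $\gamma_{000}=1$ and
\begin{gather*}
 \gamma_{100}=\sg_{21}\fl_{30}\,,\qquad
 \gamma_{010}=\fl_{10}\sg_{31}\,,\qquad
 \gamma_{001}=\sg_{11}\fl_{20}\,,\\
 \gamma_{110}=\fl_{11}\sg_{20}\fl_{30}\sg_{31}\,,\quad
 \gamma_{101}=\sg_{10}\fl_{20}\sg_{21}\fl_{31}\,,\quad
 \gamma_{011}=\fl_{10}\sg_{11}\fl_{21}\sg_{30}\,,\\
 \gamma_{111}=\sg_{10}\fl_{11}\sg_{20}\fl_{21}\sg_{30}\fl_{31}\,.
\end{gather*}
No nonempty product of the first six is scalar: inspect
$\fl_{11},\fl_{31},\fl_{21}$, and then $\fl_{30},\fl_{10},\fl_{20}$.
Multiplying all seven in the displayed order gives $-1$ on each of
the bits $10,11,20$ and $1$ on the others, so their product is $-1$.
Consequently the seven are independent.

Now let $\Gamma$ be the direct product of copies of $G$ indexed by
$w\in[m]^3$. For $a,b\in[m]$, let $t_r(a,b)\in\Gamma$ have component
$\tau_r([a=w_r],[b=w_{r+1}])$ at $w$. For $y\in[m]^3$, put
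\[
  g_y=\prod_rt_r(y_r,y_{r+1})\,.
\]
The commutation properties above hold componentwise. The component of
$g_y$ at $w$ is $\gamma_{111}$ exactly when $y=w$. Therefore the
$g_y$ are independent commuting involutions.

\subsection{The Hypercube}
\label{sect:cube}

\begin{Lem}
\label{lem:cube}
For $t\geq2$, we have $h(t)=O(\log^{C}t)$ with $O(t\log t)$ spare
bits, where $C$ is an absolute constant.
\end{Lem}

The heart of the proof is the following recurrence. For an absolute
constant $\kappa$ and all positive integers $q$ and $m$,
\begin{equation}
\label{eq:cube-rec}
  h(qm^3)=O\bigl(h(\kappa qm^2)\bigr)\,,
  \quad\text{with $O(qm^6)$ further spare bits.}
\end{equation}

A \emph{column} consists of the following registers, $O(m^6)$ bits
in all:
\begin{itemize}
\item for each row $r$ and position $p\in[m]$, a \emph{letter} from
$[m]\cup\{\alpha,\omega\}$;
\item for each $r$ and $p,y\in[m]$, a \emph{tag bit}, on which we use
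$\fl_{rpy}$;
\item for each $r$ and $p,p'\in[m]$, a \emph{link bit}, on which we
use $\up_{rpp'}$ and $\val_{rpp'}$;
\item for each $\bp\in[m]^3$, a \emph{group register} holding an
element of $\Gamma$.
\end{itemize}
Let $E^{rp}_{ba}$ be the matrix unit that changes the letter at
$(r,p)$ from $a$ to $b$. Define a permutation $T_{rpp'}$ as follows.
If the letters $a$ at $(r,p)$ and $b$ at $(r+1,p')$ are both in
$[m]$, multiply every group register $\bq$ with
$(q_r,q_{r+1})=(p,p')$ on the left by $t_r(a,b)$. Otherwise do
nothing. These permutations commute, because the three factors of
each $g_y$ do. Put
\begin{gather*}
 D_r=\sum_{p,p'}\up_{rpp'}T_{rpp'}\,,\qquad
 B_r=\sum_{p,y}\fl_{rpy}E^{rp}_{y\alpha}\,,\qquad
 B'_r=\sum_{p,y}\fl_{rpy}E^{rp}_{\omega y}\,,\\
 K_0=\sum_{\bp,y\in[m]^3}\ \prod_r
      E^{rp_r}_{y_ry_r}\val_{rp_rp_{r+1}}\,.
\end{gather*}

The matrix $K_0$ is diagonal. From $[\val,\up]=\up$ we obtain
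\[
 [[[K_0,D_1],D_2],D_3]
 =\sum_{\bp,y}\tilde g_{\bp,y}\prod_r
   E^{rp_r}_{y_ry_r}\up_{rp_rp_{r+1}}\,,
\]
where $\tilde g_{\bp,y}$ acts on the group registers only. It
multiplies register $\bp$ by $g_y$. It multiplies any other register
by at most one factor $t_r(y_r,y_{r+1})$, with $r$ independent of
$y$. Hence, for fixed $\bp$, the $\tilde g_{\bp,y}$ are commuting
involutions, and no nonempty product of distinct ones fixes a state.

Next apply $M\mapsto[B'_r,[M,B_r]]$ for each $r$. Within one term of
the last sum, only position $p_r$ fails to commute. The inner
commutator turns $E^{rp_r}_{y_ry_r}$ into
$\fl_{rp_ry_r}E^{rp_r}_{y_r\alpha}$, and the outer one turns this
into $E^{rp_r}_{\omega\alpha}$. We arrive at
\[
 K=\sum_{\bp}\Bigl(\prod_rE^{rp_r}_{\omega\alpha}
   \up_{rp_rp_{r+1}}\Bigr)\sum_y\tilde g_{\bp,y}\,.
\]

Call a state a \emph{source} if each row $r$ has no $\omega$ and
exactly one $\alpha$, say at $p_r$, and the three link bits
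$(r,p_r,p_{r+1})$ are zero. The sources form a fraction
$\frac18(m/(m+2))^{3m}\geq e^{-6}/8$ of all states. Changing these
three letters to $\omega$ and these three bits to one gives a
\emph{target}. This is a bijection from sources to targets, since a
target determines $\bp$. Call sources and targets \emph{active}.

Let $\Pi$ project onto the sources. Then $\Pi K=0$, so
$[K,\Pi]=K\Pi$. The matrix $K\Pi+(K\Pi)^{\mathsf T}$ vanishes on
inactive states. On active states it exchanges source and target and
applies $\sum_y\tilde g_{\bp,y}$. It is therefore the adjacency matrix
of a disjoint union of $m^3$-dimensional cubes.

Now take $\kappa q$ columns, and replace each of $K_0$, $D_r$, $B_r$,
$B'_r$, and $\Pi$ by its sum over the columns. Each sum has cost
$O(h(\kappa qm^2))$. For $D_r$ this follows by twisting. For $B_r$,
identify the letters with a cyclic group and replace
$E^{rp}_{y\alpha}$ by the translation that takes $\alpha$ to $y$.
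Twisting applies to the resulting matrix, and filtering retains the
entries that decrease the number of letters $\alpha$. The case of
$B'_r$ is symmetric. Matrices on different columns commute, so the
same ten commutators produce the sum of $K\Pi$ over the columns.

If $\kappa$ is large enough, at least half of the joint states have
$q$ or more active columns. Our matrix preserves the set of active
columns. Filter it by the number of targets among the first $q$
active columns, and add the transpose. On at least half of the
states, the result is a direct sum of copies of
$\fl_1+\cdots+\fl_{qm^3}$. This proves (\ref{eq:cube-rec}).

To iterate the recurrence, fix a large constant $\kappa'$ and start
from $t_0=t$. While $t_i\geq\kappa'$, put
\[
 \mu=\min\{t_i,\kappa't/t_i\}\,,\quad
 m=\lfloor\mu^{1/3}\rfloor\,,\quad
 q=\lceil t_i/m^3\rceil\,,\quad
 t_{i+1}=\kappa qm^2\,.
\]
Then $t_{i+1}\leq2\kappa t_i/m\leq t_i\mu^{-1/4}$ and $qm^6=O(t)$.
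Each step raises $\kappa't/t_i$ at least to the power $5/4$ until it
exceeds $t_i$, and from then on $t_{i+1}\leq t_i^{3/4}$. There are
thus $O(\log\log t)$ steps, each losing a constant factor. This
proves Lemma~\ref{lem:cube}.

\subsection{Sums of Products}

\begin{Lem}
\label{lem:products}
Let $\cQ$ be a family of commuting matrices. Let each member of $\cP$
be a sum of signed products of at most $L$ members of $\cQ$, and let
$t\geq2$ bound the total number of products and the sizes of both
families. Then
\[
  c(\cP)\leq C_0L\bigl(c(\cQ)+\log^{C_1}t\bigr)
\]
with $O(t\log(tL))$ further spare bits. The constants $C_0,C_1\geq1$
are absolute.
\end{Lem}

Adjoin the identity to $\cQ$. We may then assume that $L\geq2$ is a
power of two and that product number $\nu$ is
$\pm Q_{\nu,0}\cdots Q_{\nu,L-1}$. If it belongs to $P_i$, absorb the
factor $\pm\fl_i$ into $Q_{\nu,0}$. Give the product a register with
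values in $\Z/L\Z$. Let $D_\nu$ advance this register from $l$ to
$l+1$ while applying $Q_{\nu,l}$. The $D_\nu$ commute, and
\[
  \sum_\nu D_\nu^L=\sum_i\fl_iP_i\,.
\]

Let $\zeta$ be the signed permutation matrix of multiplication by
$y$ in $\Z[y]/(y^{L/2}+1)$, acting on one further register. Place the
products at leaves of a binary tree of depth $\lceil\log t\rceil$.
Give each internal node a register with values in $\Z/L\Z$. Let $S$
advance this register, and let $V$ apply $\zeta^l$ when its value is
$l$. Then $VS=\zeta SV$ and $S^L=V^L=1$. The polynomial $y^{L/2}+1$
divides the Gaussian binomial coefficient $\binom Lj_y$ for $0<j<L$.
Thus, whenever $D'$ and $D''$ commute with each other and with $S$,
$V$, and $\zeta$,
\begin{equation}
\label{eq:clifford}
  (SD'+VD'')^L=(D')^L+(D'')^L\,.
\end{equation}
Combining the two subtrees of each node in this way gives a matrix
$D=\sum_\nu\theta_\nu D_\nu$ with $D^L=\sum_\nu D_\nu^L$. Here
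$\theta_\nu$ has one factor $S$ or $V$ from each level of the tree.

It remains to show that $D$ has cost $O(c(\cQ)+\log^{O(1)}t)$. Split
$D$ according to the parity of $l$ in the moves $l\to l+1$. In either
part, the register of $\nu$ consists of one bit that is raised and a
remainder that does not change. Fix all remainders. The corresponding
diagonal block is $\sum_\nu\up_\nu\theta_\nu Q_{\nu,l(\nu)}$ for some
indices $l(\nu)$.

The factors that one level of the tree contributes to the
$\theta_\nu$ form a union of two families of commuting signed
permutation matrices. They therefore cost $O(h(t))$, and so do the
absorbed factors $\pm\fl_i$. Factors from different levels commute.
Fusing these families along a balanced tree of depth $O(\log\log t)$
loses a factor $\log^{O(1)}t$. One last fusion, with $\cQ$, gives the
diagonal block. Together with Lemma~\ref{lem:cube}, this proves
Lemma~\ref{lem:products}.

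\section{Fast M\"obius Transform over a Ring}
\label{sect:moebius}

\subsection{Truncated Transforms}

A \emph{scale} is a power of two $b<2n$. The \emph{blocks} of scale
$b$ cut $N$ into consecutive intervals of length $b$, the last
possibly shorter. For a block $v$, put $Z_v=\prod_{i\in v}(1+x_i)$.
A \emph{$d$-approximation} of $Z_v$ is an integer polynomial in the
same variables that agrees with $Z_v$ in all degrees up to $d$.

We regard polynomials as matrices by substituting $x_i=\up_i$. We
also allow $x_i=\eta\up_i$, where $\eta$ is a matrix of cost $O(1)$,
without spare bits, on a separate register. In both cases the family
$(x_i)$ costs $O(h(n))$, as we see by filtering the family $(\fl_i)$.

\begin{Lem}
\label{lem:trunc}
Fix $\epsilon>0$. For every scale and every $d\geq1$, one can choose
$d$-approximations $P_v$ for the blocks of that scale so that
$\sum_vP_v$ has either of the following costs:
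\begin{enumerate}
\item[(a)] $d\log^{O(1)}n$, with $2^{O(n^\epsilon)}$ spare bits;
\item[(b)] $d^{1+\epsilon}\log^{O(1)}n$, with no spare bits.
\end{enumerate}
The implied constants depend on $\epsilon$.
\end{Lem}

We may assume $d\leq n$. For (a), let $\cQ_d$ consist of the
elementary symmetric polynomials of degree at most $d$ in all
intervals of variables. For $d<4$, expansion into monomials and
Lemma~\ref{lem:products} give $c(\cQ_d)=\log^{O(1)}n$. Otherwise put
$L=\lceil d^\delta\rceil$, where
$\delta=\min\{\epsilon/2,1/(C_1+1)\}$. In each monomial mark every
$\lceil d/L\rceil$th variable from the left, and group the monomials
by their marked variables. This writes each member of $\cQ_d$ as a
sum of at most $n^L$ products of at most $2L+1$ members of
$\cQ_{d/L}$. Since $L^{C_1+1}=O(d)$, Lemma~\ref{lem:products} gives
\[
 \frac{c(\cQ_d)}{d}
 =O\Bigl(\frac{c(\cQ_{d/L})}{d/L}+\log^{C_1}n\Bigr)\,.
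\]
The recursion has depth $O(\log\log n)$ and uses $2^{O(n^\epsilon)}$
spare bits. A final application of Lemma~\ref{lem:products} sums the
required members of $\cQ_d$. This proves (a).

For (b), we first allow $n\log^{O(1)}n$ spare bits and work upward
through the scales. We construct $d$-approximations $P_{v,d}$ for
$d=0$ and for all powers of two $d<2n$, with $P_{v,0}=1$. The
hypothesis at scale $b$ is that
\begin{equation}
\label{eq:hyp}
  c\bigl((P_{v,d})_{v,\;d\leq\tau}\bigr)\leq K\tau^{1+\epsilon}
  \qquad\text{for all $\tau\geq1$,}
\end{equation}
where $K\geq\log^{C_1}n$. At scale $1$ the polynomials $1+x_i$ satisfy
this with $K=\log^{O(1)}n$. We pass from scale $b$ to scale $bk$ while
multiplying $K$ by a constant; the power of two $k\geq2$ is chosen
below.

Fix a power of two $d$ and put $u=\lfloor d/k\rfloor$. A block $v$ of
scale $bk$ has at most $k$ children $v'$ of scale $b$. Each child has
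the \emph{options}
\[
 P_{v',u}\ \text{ of weight $u$}\,,\qquad
 P_{v',l}-P_{v',\lfloor l/2\rfloor}\ \text{ of weight $l$}\,,
\]
where $l$ ranges over the powers of two with $u<l\leq d$. The options
sum to $P_{v',d}$. Let $P_{v,d}$ be the sum of all products of one
option from each child that have total weight at most $3d$. In an
omitted product, the options of the second kind have total weight
greater than $2d$. Such an option of weight $l$ has only terms of
degree greater than $l/2$. Hence $P_{v,d}$ is a $d$-approximation.

For an interval $I$ of children, let $E(I,\sigma)$ be the analogous
sum over $I$ with total weight exactly $\sigma\leq3d$. At most $3k+1$
weights occur. Let $\cE_\tau$ be the set of these polynomials with
$\sigma\leq\tau$, taken over all $v$. For $\tau<1$ it contains only
the constants $0$ and $1$, and has cost $O(1)$.

Let $\tau\geq1$, and let $L$ be a large constant. Scan a product in
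$E(I,\sigma)\in\cE_\tau$ from left to right. Mark a child whenever the
weight accumulated since the previous mark exceeds $\tau/L$. There
are fewer than $L$ marks. Group the products by the marked children,
their options, and the weights of the unmarked runs. This writes
$E(I,\sigma)$ as a sum of $k^{O(L)}$ signed products of at most $2L$
factors. Each factor lies in $\cE_{\tau/L}$ or is some $P_{v',l}$ with
$l\leq\tau$.

Take $k\leq\max\{2,b^{\delta'}\}$, where $\delta'>0$ is sufficiently
small in terms of $L$. There are then $O(n)$ products in all.
Lemma~\ref{lem:products} and (\ref{eq:hyp}) give
\[
 c(\cE_\tau)\leq C_2L\bigl(c(\cE_{\tau/L})+K\tau^{1+\epsilon}\bigr)
\]
with an absolute constant $C_2$. Choose $L$ with
$C_2L\leq L^{1+\epsilon}/2$. Then
$c(\cE_\tau)=O(K\tau^{1+\epsilon})$. Each $P_{v,d}$ is a sum of at
most $3k+1$ members of $\cE_{3d}$. One more application of
Lemma~\ref{lem:products} and a geometric sum over $d$ establish
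(\ref{eq:hyp}) at scale $bk$, with $O(K)$ in place of $K$.

Taking $k$ as large as permitted, we reach any prescribed scale in
$O(\log\log n)$ steps. Thus $K=\log^{O(1)}n$ throughout, and
Lemma~\ref{lem:products} gives the claimed cost for $\sum_vP_{v,d}$.
Every chain of reductions has length $\log^{O(1)}n$, and every
reduction adds $n\log^{O(1)}n$ spare bits.

Finally, we remove the spare bits. Choose a scale
$b_0=n/\log^{O(1)}n$ so small that the construction for $b_0$
variables needs at most $n-b_0$ spare bits. The other elements of $N$
then supply these bits. For $b\leq b_0$, treat the $\log^{O(1)}n$
blocks of scale $b_0$ separately and add the results. For $b>b_0$,
let $P_v$ be the product of the approximations for the blocks of
scale $b_0$ in $v$. This proves Lemma~\ref{lem:trunc}.

\subsection{Trimming}
\label{sect:trim}

We recall two observations from \cite{BHKK10,BHKK09}. Let
$\mathcal D$ be a downward closed family of subsets of a set $v$, and
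let $\mathcal D'$ be the family of their complements in $v$. Yates's
recurrence can be restricted to either family. It therefore computes
the part of the transform from $\mathcal D$ to $\mathcal D$, or from
$\mathcal D'$ to $\mathcal D'$, in $O(|v||\mathcal D|)$ operations.
The same bound holds for the part from $\mathcal D$ to $\mathcal D'$,
because
\[
 [A\subseteq X]=\sum_{Y\in\mathcal D}(-1)^{|Y|}
   [Y\subseteq A]\,[Y\subseteq v\setminus X]
 \qquad(A\in\mathcal D,\ X\in\mathcal D')\,.
\]

\subsection{The Full Transform}

\begin{Lem}
\label{lem:full}
Fix $\epsilon>0$.
\begin{enumerate}
\item[(a)] The matrix $Z$ has cost $\sqrt n\log^{O(1)}n$ with
$2^{O(n^\epsilon)}$ spare bits.
\item[(b)] Without spare bits it has cost
$n^{(1+\epsilon)/2}\log^{O(1)}n$. On functions supported on sets of
size at most $n/2-w$, where $0<w\leq n/2$, it also has cost
$(n/w)^{1+\epsilon}\log^{O(1)}n$.
\end{enumerate}
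\end{Lem}

Put $\lambda=2\sqrt{\ln n}$. Call $A$ \emph{light} on a block $v$ of
scale $b$ if $|A\cap v|<|v|/2-\lambda\sqrt b$, and \emph{heavy} if
$|A\cap v|>|v|/2+\lambda\sqrt b$. Each property holds for at most
$n^{-8}2^n$ sets.

Suppose first that every set in the support of $f$ is light on some
block of scale at most $b^*$. Assign each such set to a block of
least scale on which it is light. We treat the scales separately, so
fix a scale $b$ and write its share of $f$ as $\sum_vf_v$. A set $A$
assigned to $v$ is not light on either half of $v$. Hence
$|A\cap v|\geq|v|/2-2\lambda\sqrt b$.

Let $F_v$ be the transform of $f_v$ along the elements outside $v$.
Its computation involves only sets that are light on $v$, and so
takes $O(n^{-7}2^n)$ operations. We need $\sum_vZ_vF_v$. Apply
Lemma~\ref{lem:trunc} with $d=\lceil3\lambda\sqrt b\rceil$ to compute
\[
  \Bigl(\sum_vP_v\Bigr)\Bigl(\sum_{v'}F_{v'}\Bigr)\,.
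\]
For $v\neq v'$, the function $P_vF_{v'}$ is supported on sets that
are light on $v'$. The function $(Z_v-P_v)F_v$ is supported on sets
that are heavy on $v$. Thus the result is correct at every $X$ that
is neither light nor heavy on any block of scale $b$.

We compute the remaining values directly. For each pair $v,v'$ we
need $\hat f_v(X)$ for the sets $X$ that are light or heavy on $v'$.
If $v=v'$, apply \S\ref{sect:trim} to $F_v$. Otherwise transform
$f_v$ along $v'$, keep only the sets that are light or heavy on $v'$,
and transform along the other elements. Each pair takes
$O(n^{-7}2^n)$ operations. Altogether the cost is that of $O(\log n)$
applications of Lemma~\ref{lem:trunc} with $d=O(\lambda\sqrt{b^*})$.

For general $f$, use the largest scale $b$, whose only block is $N$.
Let $\Lambda$ and $H$ project onto the light and heavy sets, and let
$P$ be a $\lceil2\lambda\sqrt b\rceil$-approximation of $Z$. Then
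\[
  Z=Z\Lambda+HZ(1-\Lambda)+(1-H)P(1-\Lambda)\,.
\]
We have just treated $Z\Lambda$, and $HZ$ is its transpose with all
sets complemented. This gives (a) and the first bound in (b).

If $A$ is not light on any block of scale $b$, then
$|A|\geq n/2-2\lambda n/\sqrt b$. For the second bound in (b), we may
therefore take $b^*$ to be the least scale above $(2\lambda n/w)^2$.
If there is none, then $\sqrt n=O(\lambda n/w)$ and the first bound
suffices. This proves Lemma~\ref{lem:full}.

The inverse of $Z$ is its conjugate by the diagonal matrix
$(-1)^{|A|}$, and the covering product is $Z^{-1}(\hat f\hat g)$.
Theorem~\ref{thm:moebius} follows.

\subsection{Ranks near the Middle}

Let $\hat f_k$ be the M\"obius transform of the restriction of $f$ to
the sets of size $k$.

\begin{Lem}
\label{lem:ranked}
For $\lambda\sqrt n\leq w\leq n/2$, the functions $\hat f_k$ with
$k\geq n/2-w$ can all be computed in $2^nn(w/n)^{1/6}\log^{O(1)}n$
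operations.
\end{Lem}

The ranks above $n/2+\lambda\sqrt n$ take $O(2^n)$ operations by
trimming. Cover the others by the interval $|k-n/2|\leq u$ with
$u=\lambda\sqrt n$ and the intervals $n/2-2u\leq k<n/2-u$ with
$u=2^j\lambda\sqrt n\leq w$, $j\geq0$. Fix one interval and discard
the values of $f$ outside it. By Lemma~\ref{lem:full}(b), any
function supported on these ranks can be transformed at cost
$(n/u)^{4/3}\log^{O(1)}n$.

Put $J=\lceil\sqrt{n/u}\,\rceil$ and $M=\lceil(2u+1)/J\rceil=O(u/J)$.
Split $f$ into $M$ parts according to the rank modulo $M$. One part
has its ranks among $k,k+M,\ldots,k+(J-1)M$ for some $k\geq0$. Compute
its transform $F$. To separate these ranks, adjoin a variable $\eta$
with $\eta^J=0$. On one bit we have
\[
 (1-\eta\up)(1+\eta\val)(1+\up)=(1+\up)(1+\eta\val)\,.
\]
Hence, multiplying $F(X)$ by $(1+\eta)^{|X|}$ and applying
$\prod_i(1-\eta\up_i)$ gives
\begin{equation}
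\label{eq:jet}
  \sum_{j<J}(1+\eta)^{k+jM}\hat f_{k+jM}\,.
\end{equation}
Multiplication by $\eta$ is a shift on a register with $J$ states.
Since $\eta^J=0$, a $J$-approximation evaluated at $x_i=-\eta\up_i$
gives the product exactly. By Lemma~\ref{lem:trunc}(b), we obtain
(\ref{eq:jet}) in $2^nJ^{7/3}\log^{O(1)}n$ operations.

Because $(1+\eta)^M-1=M\eta+\cdots$, the polynomials
$(1+\eta)^{k+jM}$, $j<J$, form a basis of $\Z[1/M][\eta]/(\eta^J)$.
A fixed integer matrix of order $J$ thus recovers all
$\hat f_{k+jM}(X)$, multiplied by a power of $M$. Repeat the whole
computation with $M+1$ in place of $M$. The two multipliers are
coprime, so an integer combination gives the values themselves. The
number of operations for this interval is
\[
 2^n\,\frac uJ\bigl((n/u)^{4/3}+J^{7/3}\bigr)\log^{O(1)}n
 \leq2^nn(u/n)^{1/6}\log^{O(1)}n\,.
\]
Summing over the intervals proves Lemma~\ref{lem:ranked}.

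\section{Fast Subset Convolution over a Ring}
\label{sect:conv}

We prove Theorem~\ref{thm:main}. The value $(f*g)(N\setminus C)$ is
the sum of $f(A)g(B)$ over the ordered partitions $(A,B,C)$ of $N$
into three possibly empty sets. We sort these partitions by their
distance from the middle rank.

\subsection{Windows and Boxes}

Let $w_0$ be the largest power of two not exceeding $n/\log^{C_3}n$.
Here $C_3\geq3$ is a constant so large that the bound in
Lemma~\ref{lem:ranked} is $O(n2^n)$ for $w=2w_0$. By Hoeffding's
inequality, at most $2^n/n^{\omega(1)}$ sets have a size that differs
from $n/2$ by $w_0$ or more. We may spend $n^{O(1)}$ operations on
each of them.

Put $\delta(A)=\lfloor n/2\rfloor-|A|$. For a power of two $w$, the
\emph{window} of width $w$ and index $i\in\Z$ consists of the sets
with $iw\leq\delta(A)<(i+1)w$. A \emph{box} is an ordered triple of
windows of the same width that contains a partition. Classify the
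partitions by $\delta^*=\min\{\delta(A),\delta(B),\delta(C)\}$.
\begin{enumerate}
\item[(i)] For a power of two $w\geq w_0$, the partitions with
$w\leq\delta^*<2w$ are those in the boxes of width $w$ whose least
index is $1$.
\item[(ii)] The partitions with $-w_0\leq\delta^*<w_0$ are those in
the boxes of width $w_0$ whose least index is $-1$ or $0$. We call
the two windows with these indices \emph{central}.
\item[(iii)] The remaining partitions have $\delta^*<-w_0$.
\end{enumerate}
Only $O(\log\log n)$ widths occur. Since the three sizes sum to $n$,
cases (i) and (ii) use $O(n/w)$ boxes of width $w$.

In case (iii), one set is larger than $n/2+w_0$ and the other two are
smaller than $n/2-w_0$. Fix the three sizes. As they sum to $n$, the
indicator of a partition is
$\sum_X(-1)^{|N\setminus X|}[A\cup B\cup C\subseteq X]$. Only sets
$X$ larger than $n/2+w_0$ contribute. Two transforms, a pointwise
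product, and a transposed transform, all trimmed as in
\S\ref{sect:trim}, evaluate the contribution. Case (iii) thus takes
$o(2^n)$ operations in total.

From now on we fix a width $w$. It suffices to handle its boxes in
$2^nn(\log\log n)^{O(1)}$ operations.

\subsection{Encoding Sets by Exponents}

We shall need more than $n$ evaluation points. To obtain them without
waste, we move a few elements of $N$ into the exponent. Put
$n_0=\lceil\log n\rceil$, $N'=N\setminus[n_0]$, and $n'=n-n_0$. For
$A\subseteq N$, write $A'=A\cap N'$ and
$\langle A\rangle=\sum_{j\in A\cap[n_0]}2^{j-1}$. A triple $(A,B,C)$
is a partition if and only if
\[
 A'\cup B'\cup C'=N'\,,\quad
 \langle A\rangle+\langle B\rangle+\langle C\rangle=2^{n_0}-1\,,\quad
 |A|+|B|+|C|=n\,.
\]
Indeed, writing $2^{n_0}-1$ as a sum of powers of two takes at least
$n_0$ terms, with equality only for the binary expansion.

Put $\ell=3w2^{n_0}$ and
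\[
 \chi(A)=3\cdot2^{n_0}\bigl(\delta(A)\bmod w\bigr)+\langle A\rangle\,,
 \qquad 0\leq\chi(A)<\ell\,.
\]
Within one box, the last two conditions are equivalent to
$\chi(A)+\chi(B)+\chi(C)=E$ for a number $0\leq E<3\ell$ that depends
on the box. The residue of $E$ modulo $\ell$ is the same for all
boxes, so at most three values occur. The indicator of a partition in
the box is
\begin{equation}
\label{eq:indicator}
 [\chi(A)+\chi(B)+\chi(C)=E]
 \sum_{X\subseteq N'}(-1)^{|N'\setminus X|}
 [A'\cup B'\cup C'\subseteq X]\,.
\end{equation}

\subsection{The Choice of Moduli}

We use monic polynomials $\mu_1,\ldots,\mu_m\in\Z[z]$ of a common
degree $e$, where $m=\lceil12\ell/e\rceil$. The algorithm is run
twice.

In the first run, $e=1$ and $\mu_s=z-s$. The pairwise resultants have
no prime factor above $12\ell$. In the second run,
$e=\lceil\log(26\ell)\rceil$. Modulo any prime $p$ there are at least
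$p^e/(2e)\geq m$ monic irreducible polynomials of degree $e$. By
Chinese remaindering on the coefficients, we can choose the $\mu_s$
to be distinct and irreducible modulo every prime $p\leq12\ell$.
None of these primes then divides a pairwise resultant.

In both runs, $e=O(\log n)$, $m\geq n$, and $12\ell\leq me\leq13\ell$.
Put $M=\prod_s\mu_s$. The $\mu_s$ become pairwise comaximal once
their resultants are inverted. Hence there are $c_s\in\Z[z]$ with
$\sum_sc_sM/\mu_s=\Delta$, where $\Delta$ is a power of the product
of the resultants. For every polynomial $p$ of degree less than
$12\ell$, over any ring,
\begin{equation}
\label{eq:crt}
  \Delta p=\sum_s(c_sp\bmod\mu_s)\,M/\mu_s\,,
\end{equation}
since the two sides are congruent modulo $M$ and have smaller degree
than $M$. Each run will compute $\Delta$ times the desired
contribution. The two values of $\Delta$ are coprime, so an integer
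combination gives the contribution itself.

\subsection{Orders That Suit a Set}
\label{sect:orders}

Consider a nonempty window of index $i\geq1$. Put $\gamma=iw/(2n)$.
Its sets satisfy $|A'|\leq(1/2-\gamma)n'$. Choose
$k_0=O(\gamma^{-2}\log(1/\gamma))$ so that
\begin{equation}
\label{eq:tail}
  \sum_{k\geq k_0}\exp(-\gamma^2k/2)\leq2^{-39}\,.
\end{equation}
Note that $k_0=\log^{O(1)}n$. An order of $N'$ \emph{suits} $A$ if,
for every $k_0\leq k\leq n'$, at most $(1-\gamma)k/2$ of its first
$k$ elements belong to $A$.

By Hoeffding's inequality and (\ref{eq:tail}), a random order fails
to suit a given set of the window with probability at most $2^{-39}$.
Among $m$ independent random orders, more than $m/13$ fail with
probability at most $2^m2^{-39m/13}<2^{-n}$. We can therefore fix
orders $\pi_1,\ldots,\pi_m$ for the window so that each of its sets
is suited by all but at most $m/13$ of them.

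Suppose that a function on $2^{N'}$ is supported on sets suited by
$\pi_s$. Apply Yates's steps in the reverse of this order. When
$k\geq k_0$ elements remain, the first $k$ coordinates are still
untouched, so at most a fraction $\exp(-\gamma^2k/2)$ of the array
can be nonzero. By (\ref{eq:tail}), all steps but the last $k_0$ take
$O(2^{n'})$ operations together.

For the last $k_0$ elements we use Lemma~\ref{lem:full}(a), with a
constant $\epsilon$ so small that $k_0^\epsilon\leq\sqrt{\log n}$.
The other $n'-k_0$ elements supply the $2^{O(\sqrt{\log n})}$ spare
bits. The whole transform takes
\begin{equation}
\label{eq:suited}
  2^{n'}\sqrt{k_0}\,\log^{O(1)}k_0
  \leq2^{n'}\,\frac n{iw}\,(\log\log n)^{O(1)}
\end{equation}
operations. The same bound holds for the transposed transform when
only its values at suited sets are required.

\subsection{Interpolation with Erasures}

For $A$ in a window of index $i\geq1$, let $q_A$ be the product of
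those $\mu_s$ for which $\pi_s$ does not suit $A$. Its degree is at
most $me/13\leq\ell$. For $A$ in a central window, put $q_A=1$.
Represent $A$ by the polynomial
\[
  p_A=z^{3\ell+\chi(A)}-\bigl(z^{3\ell+\chi(A)}\bmod q_A\bigr)\,.
\]
Thus $p_A\equiv0\pmod{\mu_s}$ whenever $\pi_s$ does not suit $A$.

The subtracted remainder has degree less than $\ell$, while the
leading term has degree less than $4\ell$. Consequently
\[
 p_Ap_Bp_C=z^{9\ell+\chi(A)+\chi(B)+\chi(C)}
  +(\text{terms of degree less than }9\ell)\,.
\]
Let $\phi_{s,E}(p)$ be the coefficient of $z^{9\ell+E}$ in
$(c_sp\bmod\mu_s)M/\mu_s$. This linear functional has integer
coefficients and depends only on $p\bmod\mu_s$. By (\ref{eq:crt}),
\begin{equation}
\label{eq:filter}
 \sum_s\phi_{s,E}(p_Ap_Bp_C)
 =\Delta\,[\chi(A)+\chi(B)+\chi(C)=E]\,.
\end{equation}

\subsection{The Algorithm}

First, for each window $\cW$ in use, each $s$, and each
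$X\subseteq N'$, compute
\[
 F_{\cW,s}(X)=\sum_{A\in\cW,\ A'\subseteq X}f(A)\,(p_A\bmod\mu_s)\,,
\]
and define $G_{\cW,s}$ from $g$ in the same way. Second, compute
\[
 H_{\cW,E,s}(X)=\sum F_{\cW_1,s}(X)\,G_{\cW_2,s}(X)\,,
\]
where the sum runs over the boxes $(\cW_1,\cW_2,\cW)$ in use that
have the value $E$. Third, for each $C\in\cW$, output
\begin{equation}
\label{eq:output}
 \sum_E\sum_s\phi_{s,E}\Bigl(p_C\sum_{C'\subseteq X\subseteq N'}
   (-1)^{|N'\setminus X|}H_{\cW,E,s}(X)\Bigr)\,.
\end{equation}
By (\ref{eq:indicator}) and (\ref{eq:filter}), this is $\Delta$ times
the contribution of these boxes to $(f*g)(N\setminus C)$. Values of
$f$ always stand to the left of values of $g$, so the ring need not
be commutative. It remains to count the operations.

\emph{The products.} The second step multiplies $O(n/w)\cdot m2^{n'}$
pairs of polynomials of degree less than $e=O(\log n)$. Since
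$me2^{n'}=O(w2^n)$, it takes $2^nn(\log\log n)^{O(1)}$ operations.

\emph{A window of index $i\geq1$.} We can afford polynomial work for
each set in the window, so only the sums over subsets and supersets
matter. Each coefficient of $F_{\cW,s}$ or $G_{\cW,s}$ is the
transform of a function supported on sets suited by $\pi_s$. In
(\ref{eq:output}), the term of $s$ vanishes unless $\pi_s$ suits $C$.
The first and third steps therefore need $O(me)$ transforms of the
kind bounded in (\ref{eq:suited}). They take
$2^n(n/i)(\log\log n)^{O(1)}$ operations. Summing over $i\leq n/w$
contributes a further factor $O(\log\log n)$.

\emph{A central window.} Here $w=w_0$, and $p_A$ is a monomial
determined by $A\cap[n_0]$ and $|A'|$. Moreover,
$|A'|\geq n'/2-2w_0$. Apply Lemma~\ref{lem:ranked} on $N'$ once for
each value of $A\cap[n_0]$. In $O(n2^n)$ operations this gives the
polynomials $\sum_{A\in\cW,\,A'\subseteq X}f(A)p_A$ for all $X$.
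Reducing them modulo all $\mu_s$ takes
$O(2^{n'}\ell\log^3\ell)=O(n2^n)$ operations. The same applies to $g$.

For the third step, observe that the $H_{\cW,E,s}(X)$ are congruent,
modulo the respective $\mu_s$, to a single polynomial $H_{\cW,E}(X)$
of degree less than $8\ell$. This polynomial is the same sum formed
with the unreduced $p_A$ and $p_B$. Recover $\Delta H_{\cW,E}(X)$ by
(\ref{eq:crt}). In (\ref{eq:output}) we then need the signed sum,
over $X\supseteq C'$, of its coefficient of $z^{6\ell+E-\chi(C)}$.
For each value of $C\cap[n_0]$, this is a transposed ranked transform
on $O(w_0)$ ranks. The third step thus also takes $O(n2^n)$
operations.

Summing over the two runs and the $O(\log\log n)$ widths completes
the proof of Theorem~\ref{thm:main}.

\subsection{Variants and Extensions}
\label{sect:variants}

The packing product of \cite{BHKK07} is the M\"obius transform of
$f*g$, and the intersecting covering product is the covering product
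minus $f*g$. Both therefore satisfy the bound of
Theorem~\ref{thm:main}. For $k\geq2$, repeated squaring gives the
$k$-fold convolution of $f$ with itself in
$2^nn(\log k)(\log\log n)^{O(1)}$ ring operations. For example, when
$f$ indicates the independent sets of an $n$-vertex graph, the result
lists the number of proper $k$-colorings of every induced subgraph.

\end{document}
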